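\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Supercritical equations in domains with a cavity]{Supercritical Lane--Emden equations in domains with a cavity via polynomial resolvent estimates}
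\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Dirichlet problem for $-\Delta u=|u|^{p-1}u$ on a smooth bounded domain in $\R^n$, for large $p$. We prove that if the boundary is disconnected, then a nontrivial solution exists for every $p$ outside a set of finite measure. No symmetry is assumed, and the cavity may have any size and shape. The solution can be taken positive for an open dense set of such domains, which contains all star-shaped rings. We also obtain large solutions of the Gelfand problem in every dimension. The solutions concentrate on level sets of a harmonic function, and the linearized equation then contains a Helmholtz operator on these hypersurfaces, with $p$ in the role of the frequency. The proof combines a polynomial resolvent estimate, valid for most $p$, with approximate solutions of arbitrarily high order.
\end{abstract}

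\maketitle

\section{Introduction and statement of results}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded connected open set with $C^\infty$ boundary. The Lane--Emden problem asks for nontrivial solutions of
\begin{equation}\label{eq_LE}
\begin{cases}
-\Delta u=|u|^{p-1}u&\text{in }\Omega,\\
u=0&\text{on }\p\Omega,
\end{cases}
\end{equation}
where $p>1$. Variational methods provide them on every domain if $n=2$ or $p<\frac{n+2}{n-2}$. For $n\ge3$ and $p\ge\frac{n+2}{n-2}$ the answer depends on $\Omega$. There are no positive solutions on a star-shaped domain \cite{Poh}, while an annulus carries one for every $p$ \cite{KW}. At the critical exponent, Bahri and Coron \cite{BC} found a positive solution whenever $\Omega$ has nontrivial reduced homology with $\Z_2$ coefficients. Rabinowitz asked whether topology also forces existence above the critical exponent, see \cite{Bre}. Passaseo \cite{Pas1,Pas2} showed that in general it does not. For each $1\le k\le n-3$ he constructed a domain, homotopy equivalent to $\mathbb S^k$, on which \eqref{eq_LE} has only the zero solution for all large $p$.

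These examples leave open the basic case of nontrivial topology, that of a domain with a \emph{cavity}, by which we mean that $\p\Omega$ is disconnected. The supercritical existence results known to us for such domains require either a symmetry, see \cite{KW,CFP}, or a degenerating geometry. Small holes are treated in \cite{dPFM} for $p$ close to the critical exponent. They are treated by del Pino and Wei \cite{dPW} for every supercritical $p$ outside a discrete set, with the admissible radius of the hole depending on $p$. Thin shells are treated in \cite{BCGP,PPS}, for widths which avoid resonances.

The behavior as $p\to\infty$ of the radial solutions on an annulus was found by Grossi \cite{Gro} and, for nodal solutions, by Pacella and Salazar \cite{PS}. These solutions concentrate on spheres, with the profile of the one-dimensional Liouville equation. Without symmetry, the closest result is that of Kowalczyk, Pistoia and Vaira \cite{KPV}. On a doubly connected planar domain, and for a sequence $\lambda\to0$, they construct solutions of $-\Delta u=\lambda e^u$ which concentrate on a closed curve.

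In a different subject, Krupchyk, Ma, Sahoo, Salo and St-Amant \cite{KMSSS} solved an inverse problem at high frequency on manifolds with trapped geodesics. Motivated by \cite{LSW}, they deduce from the spectral theorem and a rough Weyl law that the resolvent of the Laplacian is polynomially bounded for most frequencies. Quasimodes of high enough order can then be corrected to exact solutions, whatever the geodesic flow. Our aim is to carry this idea over to \eqref{eq_LE}, with the exponent as the frequency, and to show that a cavity forces existence for most large $p$.

The limit profiles are built from a function satisfying the following condition:
\begin{itemize}
\item[(H)] $H\in C^\infty(\overline\Omega)$ is harmonic and nonconstant, it equals an even integer on each component of $\p\Omega$, and every odd integer is a regular value of $H$.
\end{itemize}
Let $\Theta:\R\to[-1,1]$ be the $4$-periodic function with $\Theta(\tau)=\tau$ on $[-1,1]$ and $\Theta(\tau)=2-\tau$ on $[1,3]$. We write $|J|$ for the Lebesgue measure of $J\subset\R$. Our exceptional sets $J\subset[1,\infty)$ will satisfy
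\begin{equation}\label{eq_J}
|J\cap[P,\infty)|\le CP^{-N}\quad\text{for all }P\ge1.
\end{equation}

\begin{thm}\label{thm_main}
Let $H$ satisfy {\rm(H)} and let $N\ge1$. There are $C,p_0>0$ and a set $J$ satisfying \eqref{eq_J} such that, for every $p\ge p_0$ with $p\notin J$, the problem \eqref{eq_LE} has a nontrivial solution $u_p\in C^2(\overline\Omega)$ with
\begin{equation}\label{eq_profile}
\big\|p^{-\frac1{p-1}}u_p-\Theta(H)\big\|_{L^\infty(\Omega)}\le\frac Cp .
\end{equation}
If $0\le H\le2$, then $u_p>0$ in $\Omega$.
\end{thm}

\begin{exmp}\label{ex_ring}
Let $\Omega=D_1\setminus\overline{D_0}$, where $0\in D_0\Subset D_1$ and both smooth domains are star-shaped with respect to $0$. Let $H$ be harmonic with $H=2$ on $\p D_0$ and $H=0$ on $\p D_1$. The harmonic function $x\cdot\nabla H$ is nonpositive on $\p\Omega$ and is not identically zero, so it is negative in $\Omega$. Hence {\rm(H)} holds, and every star-shaped ring carries positive solutions for most large $p$.
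\end{exmp}

A function satisfying (H) exists as soon as there is a cavity. This leads to our main result.

\begin{thm}\label{thm_cavity}
Let $\Omega$ be any smooth bounded domain in $\R^n$ with disconnected boundary.
\begin{itemize}
\item[(i)] For all integers $k,N\ge1$ there is a set $J$ satisfying \eqref{eq_J} such that \eqref{eq_LE} has at least $k$ pairs $\pm u$ of nontrivial solutions for every $p>1$, $p\notin J$.
\item[(ii)] Among such domains, those which admit a function $0\le H\le2$ satisfying {\rm(H)} form an open dense set in the $C^\infty$ topology. For them, one of the solutions in {\rm(i)} may be taken positive.
\end{itemize}
\end{thm}

\begin{rem}
To our knowledge, Theorem \ref{thm_cavity} is the first supercritical existence result which applies to every domain with a cavity. By Passaseo's examples, the cavity cannot be replaced by nontrivial homology in a degree $k\le n-3$. We make no claim for $p\in J$, and $J$ may contain a long initial interval. We also do not obtain positive solutions when the relevant level set of $H$ is singular.
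\end{rem}

The same proof applies to the Gelfand problem
\begin{equation}\label{eq_Gelfand}
-\Delta u=\lambda e^u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\p\Omega.
\end{equation}
It extends the existence theorem of \cite{KPV} to every dimension and any number of cavities.

\begin{thm}\label{thm_Gelfand}
Let $H$ satisfy {\rm(H)} and $0\le H\le 2$, and let $N\ge1$. There are $C,p_0>0$ and a set $J$ satisfying \eqref{eq_J} such that, for $p\ge p_0$, $p\notin J$, and $\lambda=p^2e^{-p}$, the problem \eqref{eq_Gelfand} has a solution with $\|u-p\,\Theta(H)\|_{L^\infty(\Omega)}\le C$.
\end{thm}

We now describe the proof. The solutions have a layer of width $1/p$ along the hypersurface $\Gamma=\{H\in2\Z+1\}$. The linearized operator is a Schr\"odinger operator with a thin well along $\Gamma$. On the transversal ground state of this well it reduces, to leading order, to a Helmholtz operator on $\Gamma$ at frequency $p/2$. One therefore cannot expect invertibility for all $p$, and we know nothing about the geodesics of $\Gamma$. This is the situation of \cite[Theorem 2.1]{KMSSS}, and our Theorem \ref{thm_resolvent} is modeled on that result. The use of Weyl's law and eigenvalue variation to avoid resonances in layer problems goes back to Malchiodi and Montenegro \cite{MM1,MM2}.

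Two features of our problem require new arguments. First, $p$ is not a spectral parameter, so we must prove that all eigenvalues cross zero in the same direction. Second, the well has a zero energy resonance, so there is no spectral gap separating the layer from the rest of $\Omega$. A Rellich multiplier bounds the speed of an eigenvalue from below by the tangential energy of its eigenfunction. A compactness argument then shows that this energy is large. Otherwise the eigenfunction, after a change of sign across $\Gamma$, would converge to a Dirichlet eigenfunction of $\Omega$ below the bottom of the spectrum. Once the resolvent estimate is known, a matched asymptotic expansion takes the place of the Gaussian beams of \cite{KMSSS}.

The resolvent estimate occupies Section \ref{sec_resolvent}. Theorems \ref{thm_main}, \ref{thm_cavity} and \ref{thm_Gelfand} are proved in Sections \ref{sec_main}, \ref{sec_cavity} and \ref{sec_Gelfand}. Appendix \ref{app_1d} contains a one-dimensional inequality, and Appendix \ref{app_trans} solves a transmission problem. All functions are real-valued, and $\jap s=(1+s^2)^{1/2}$.

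\section{Polynomial resolvent estimates for a thin well along a hypersurface}
\label{sec_resolvent}

Let $H$ satisfy (H). Then $\Gamma=\{H\in2\Z+1\}$ is a nonempty compact smooth hypersurface in $\Omega$. Near the level set $\{H=j\}$, $j$ odd, put $t=H-j$. For small $t_0>0$, the flow of $\nabla H/|\nabla H|^2$ identifies the collar $\{|t|<4t_0\}$ with $(-4t_0,4t_0)\times\Gamma$. In the resulting coordinates $(t,y)$, the Euclidean metric is $\rho\,dt^2+\gamma_t$, where $\rho=|\nabla H|^{-2}$ and $\gamma_t$ is a metric on $\Gamma$. The equation $\Delta t=0$ says that the measure $dm=\rho^{-1/2}dS_{\gamma_t}$ on $\Gamma$ does not depend on $t$. Hence
\begin{equation}\label{eq_coord}
dx=\rho\,dt\,dm,\qquad \rho\Delta=\p_t^2+\cD(t),\qquad \cD(t)=\operatorname{div}_m(A\nabla_y\,\cdot\,),
\end{equation}
where $A=\rho\gamma_t^{-1}$ and $\nabla_y$ is the differential on $\Gamma$. We decrease $t_0$ so that $2A+t\p_tA\ge A$ in the collar.

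The functions $\kappa=\Theta(H)|_\Gamma$ and $\omega=\Theta'(H)|_{\Omega\setminus\Gamma}$ are locally constant with values $\pm1$. In the collar,
\begin{equation}\label{eq_signs}
\Theta(H)=\kappa(1-|t|),\qquad \omega=-\kappa\operatorname{sgn}t .
\end{equation}
Fix cutoff functions $\chi_0\in C_0^\infty((-t_0,t_0))$ and $\chi_1\in C_0^\infty((-3t_0,3t_0))$, with $\chi_0=1$ for $|t|\le t_0/2$ and $\chi_1=1$ for $|t|\le2t_0$.

Let $\cS$ be the space of smooth functions of $(s,y)\in\R\times\Gamma$ all of whose derivatives are $\cO(\jap s^{-\infty})$. Given $s_0\in C^\infty(\Gamma)$, set
\begin{equation}\label{eq_q0}
q_0=\frac12\sech^2\frac{s-s_0}2,\qquad Z=\tanh\frac{s-s_0}2,\qquad e=\frac12\sech\frac{s-s_0}2 .
\end{equation}
Then $Z_{ss}+q_0Z=0$, $e_{ss}+q_0e=e/4$, and $\int e^2ds=1$. Let $K\ge1$, and let $q_1,\dots,q_K\in\cS$ be such that
\begin{equation}\label{eq_orth}
\int_\R q_1(s,y)Z(s,y)^2\,ds=0,\qquad y\in\Gamma .
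\end{equation}
For $0<\e<1$ we define
\begin{equation}\label{eq_V}
Q_\e(t,y)=\e^{-2}\chi_0(t)\sum_{k=0}^K\e^kq_k(t/\e,y),\qquad V_\e=\rho^{-1}Q_\e,
\end{equation}
extended by zero outside the collar. Let $L_\e=-\Delta-V_\e$ be the self-adjoint operator on $L^2(\Omega)$ with the Dirichlet boundary condition. Throughout, $s=t/\e$.

\begin{thm}\label{thm_resolvent}
Given $N\ge1$, there are $\e_0,C>0$ and a set $J$ satisfying \eqref{eq_J} such that $L_\e$ is invertible and
\[
\|L_\e^{-1}\|_{L^2(\Omega)\to L^2(\Omega)}\le\e^{-N-n-2}
\]
for all $0<\e<\e_0$ with $\e^{-1}\notin J$.
\end{thm}

The proof uses two lemmas on eigenfunctions with small eigenvalues. Let $\lambda_1\le\lambda_2\le\dots$ be the Dirichlet eigenvalues of $-\Delta$ on $\Omega$, and put $\sigma_0=\lambda_1/2$. Consider $\phi\ne0$ with
\begin{equation}\label{eq_eig}
L_\e\phi=\sigma\phi,\qquad|\sigma|\le\sigma_0 .
\end{equation}
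Since $V_\e$ vanishes outside $\{|t|<t_0\}$, Caccioppoli's inequality gives
\begin{equation}\label{eq_Cacc}
\|\nabla\phi\|_{L^2(\Omega\setminus\{|t|<2t_0\})}\le C\|\phi\|_{L^2(\Omega)} .
\end{equation}
We regard $\varphi=\chi_1\phi$ as a compactly supported function on $\R\times\Gamma$. It satisfies
\begin{equation}\label{eq_local}
-\varphi_{tt}-\cD(t)\varphi-Q_\e\varphi=F,\qquad F=\sigma\rho\varphi-2\chi_1'\phi_t-\chi_1''\phi,
\end{equation}
and $\|F\|_{L^2}\le C\|\phi\|_{L^2(\Omega)}$ by \eqref{eq_Cacc}. With $\Phi(s,y)=\varphi(\e s,y)$, we set
\[
\cT(\phi)=\int\jap{A\nabla_y\varphi,\nabla_y\varphi}\,dt\,dm,\qquad
\cN(\phi)=\|\phi\|_{L^2(\Omega)}^2+\int\jap s^{-4}\Phi^2\,ds\,dm .
\]

\begin{lem}\label{lem_virial}
There is $C_1$, independent of $\e$, such that every solution of \eqref{eq_eig} satisfies
\[
-\e\int_\Omega(\p_\e V_\e)\phi^2\,dx\ge\cT(\phi)-C_1\cN(\phi).
\]
\end{lem}

\begin{proof}
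Multiply \eqref{eq_local} by $2t\varphi_t-\varphi$ and integrate with respect to $dt\,dm$. The term $\varphi_{tt}$ contributes zero, and integration by parts in the other two terms gives
\[
\int(2Q_\e+t\p_tQ_\e)\varphi^2=\int\jap{(2A+t\p_tA)\nabla_y\varphi,\nabla_y\varphi}+\int F\,(2t\varphi_t-\varphi).
\]
The first term on the right is at least $\cT(\phi)$. The second is $\cO(\|\phi\|_{L^2}^2)$. To see this, integrate by parts in $t$ for the part $\sigma\rho\varphi$ of $F$, and use \eqref{eq_Cacc} for the rest. Finally, \eqref{eq_V} shows that
\[
-\e\p_\e Q_\e=2Q_\e+t\p_tQ_\e+\cO(\e^{-1}\jap s^{-4}).
\]
Since $dt=\e\,ds$, the last term contributes $\cO(\cN(\phi))$.
\end{proof}

\begin{lem}\label{lem_compact}
For every $M>0$ there is $\e_0>0$ such that, for $\e<\e_0$, every nonzero solution of \eqref{eq_eig} satisfies $\cT(\phi)>M\cN(\phi)$.
\end{lem}

\begin{proof}
Suppose not. Then along a sequence $\e\to0$ there are solutions with $\cN(\phi)=1$, $\cT(\phi)\le M$, and $\sigma\to\sigma_\infty\in[-\sigma_0,\sigma_0]$. The constants below may depend on $M$ but not on $\e$.

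\emph{Step 1: the shape of $\phi$ in the layer.} We have $Q_\e=\e^{-2}\big(q_0+\cO(\e\jap s^{-4})\big)$. Testing \eqref{eq_local} against $\eta(t,y)=Y(t/\e,y)$ therefore gives
\begin{equation}\label{eq_weak}
\begin{aligned}
\frac1\e\bigg|\int(\Phi_sY_s-q_0\Phi Y)\,ds\,dm\bigg|
\le{}&C\big(\|\nabla_y\eta\|_{L^2(dt\,dm)}+\|\eta\|_{L^2(dt\,dm)}\big)\\
&+C\bigg(\int\jap s^{-4}Y^2\,ds\,dm\bigg)^{1/2}.
\end{aligned}
\end{equation}
The choice $Y=\Phi$ yields
\begin{equation}\label{eq_en1}
\int(\Phi_s^2-q_0\Phi^2)\,ds\,dm\le C\e .
\end{equation}
Next let $a(y)=\int\Phi e\,ds$. We have $\|a\|_{L^2(\Gamma)}\le C$ and $\|\nabla_ya\|_{L^2(\Gamma)}^2\le C(\e^{-1}\cT(\phi)+1)\le C/\e$. Thus the right hand side of \eqref{eq_weak} is bounded for $Y=ae$. The left hand side equals $\|a\|_{L^2(\Gamma)}^2/(4\e)$, and so
\begin{equation}\label{eq_en2}
\|a\|_{L^2(\Gamma)}^2\le C\e .
\end{equation}
We apply Lemma \ref{lem_1d} to $\Phi(\cdot+s_0(y),y)$ for each $y$ and integrate over $\Gamma$. Since $s_0$ is bounded, \eqref{eq_en1} and \eqref{eq_en2} give
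\begin{equation}\label{eq_decomp}
\Phi=\alpha(y)Z+R,\qquad\int\big(R_s^2+\jap s^{-4}R^2\big)\,ds\,dm\le C\e .
\end{equation}
It follows that $\|\alpha\|_{L^2(\Gamma)}\le C$ and $\|R(s,\cdot)\|_{L^2(\Gamma)}^2\le C\e\jap s$.

\emph{Step 2: passage to the limit.} Put $\delta=\e^{1/2}$ and $\Omega_\e=\Omega\setminus\{|t|\le\delta\}$. We have $\varphi_t=\e^{-1}(\alpha Z_s+R_s)$, and $Z_s$ is exponentially small for $|t|\ge\delta$. Hence \eqref{eq_decomp}, the bound on $\cT(\phi)$, and \eqref{eq_Cacc} show that $\|\phi\|_{W^{1,2}(\Omega_\e)}\le C$. Step 1 also gives
\[
\|\phi\|_{L^2(\{|t|\le\delta\})}^2\le C\delta,\qquad\|\phi(\pm\delta,\cdot)\mp\alpha\|_{L^2(\Gamma)}\to0 .
\]
A change of the variable $t$ which tends to the identity in $C^1$ on each side of $\Gamma$ identifies $\Omega_\e$ with $\Omega\setminus\Gamma$. The embedding of $W^{1,2}$ into $L^2$ and the trace map into $L^2(\Gamma)$ are compact. Along a subsequence we therefore have $\phi\to\phi_\infty$ in $L^2(\Omega)$ and $\alpha\to\alpha_\infty$ in $L^2(\Gamma)$. Here $\phi_\infty\in W^{1,2}(\Omega\setminus\Gamma)$ vanishes on $\p\Omega$ and has the traces $\pm\alpha_\infty$ at $t=\pm0$. By \eqref{eq_signs},
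\[
\psi:=\omega\phi_\infty\in W^{1,2}_0(\Omega).
\]
Passing to the limit in $\cN(\phi)=1$ gives $\|\psi\|_{L^2}^2+\int\jap s^{-4}\alpha_\infty^2Z^2\,ds\,dm=1$. Since $\alpha_\infty$ is, up to sign, the trace of $\psi$ on $\Gamma$, we conclude that $\psi\ne0$.

\emph{Step 3: the limit equation.} Define $Z_\e\in C^\infty(\overline\Omega)$ by $Z_\e=-\chi_1\kappa Z(t/\e,y)+(1-\chi_1)\omega$. It is bounded and converges to $\omega$ off $\Gamma$. Let $\zeta\in C_0^\infty(\Omega)$. In $\{|t|\le t_0/2\}$, the identity $Z_{ss}+q_0Z=0$ and the fact that $\nabla_yZ$ decays rapidly in $s$ give
\[
L_\e(\zeta Z_\e)=-Z_\e\Delta\zeta+\frac{\kappa}{\e\rho}\big(2\zeta_tZ_s+\zeta q_1Z\big)+\cO(\jap s^{-4}).
\]
In the rest of $\Omega$ we have $L_\e(\zeta Z_\e)=-Z_\e\Delta\zeta+\cO(\e^\infty)$. We insert these expressions into
\[
\int_\Omega\phi\,L_\e(\zeta Z_\e)\,dx=\sigma\int_\Omega\phi\,\zeta Z_\e\,dx .
\]
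The error terms contribute $\cO(\e)$. By \eqref{eq_decomp}, the contribution of the term with $\e^{-1}$ converges to
\[
\int_\Gamma\kappa\alpha_\infty\bigg(2\zeta_t(0,y)\int_\R ZZ_s\,ds+\zeta(0,y)\int_\R q_1Z^2\,ds\bigg)dm .
\]
This vanishes, because $Z^2\to1$ at both ends and because of \eqref{eq_orth}. We obtain $-\int\psi\Delta\zeta\,dx=\sigma_\infty\int\psi\zeta\,dx$ for all $\zeta$. Thus $\sigma_\infty$ is a Dirichlet eigenvalue of $-\Delta$ on $\Omega$, which contradicts $\sigma_\infty<\lambda_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_resolvent}]
Let $\sigma_1(\e)\le\sigma_2(\e)\le\dots$ be the eigenvalues of $L_\e$. The map $\e\mapsto V_\e\in L^\infty(\Omega)$ is $C^1$, so each $\sigma_j$ is locally Lipschitz. At a point of differentiability,
\[
\sigma_j'(\e)=-\int_\Omega(\p_\e V_\e)\phi^2\,dx
\]
for some normalized eigenfunction $\phi$ with eigenvalue $\sigma_j(\e)$. Indeed, let $\phi$ be a limit of normalized eigenfunctions $\tilde\phi$ for $\sigma_j(\tilde\e)$ as $\tilde\e\to\e$, and use
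\[
\big(\sigma_j(\tilde\e)-\sigma_j(\e)\big)\int\tilde\phi\phi\,dx=-\int(V_{\tilde\e}-V_\e)\tilde\phi\phi\,dx .
\]
Take $\e_0<1$ from Lemma \ref{lem_compact} with $M=C_1+1$. Together with Lemma \ref{lem_virial}, this shows that $\sigma_j'(\e)\ge1$ for almost every $\e<\e_0$ with $|\sigma_j(\e)|\le\sigma_0$. In particular, the truncation of $\sigma_j$ at the levels $\pm\sigma_0$ is nondecreasing, and
\begin{equation}\label{eq_one}
|\{\e\in(0,\e_0):|\sigma_j(\e)|\le r\}|\le2r,\qquad0<r<\sigma_0 .
\end{equation}

Put $\nu=N+n+2$, and decrease $\e_0$ so that $(2\e_0)^\nu<\sigma_0$. Let $B$ be the set of $\e\in(0,\e_0)$ such that $|\sigma_j(\e)|<\e^\nu$ for some $j$. For $\e\notin B$, the spectral theorem gives $\|L_\e^{-1}\|\le\e^{-\nu}$.

By the min-max principle and Weyl's law,
\[
\sigma_j(\e)\ge\lambda_j-C\e^{-2}\ge cj^{2/n}-C\e^{-2}.
\]
Hence only $\cO(2^{ln})$ indices $j$ contribute to $B\cap[2^{-l-1},2^{-l}]$. By \eqref{eq_one}, this set has measure $\cO(2^{l(n-\nu)})$. For $J=\{\e^{-1}:\e\in B\}$ we get
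\[
|J\cap[2^l,2^{l+1}]|\le C2^{l(n+2-\nu)}=C2^{-lN}.
\]
Summing over $l$ proves \eqref{eq_J}.
\end{proof}

\begin{cor}\label{cor_resolvent}
For $\e$ as in Theorem \ref{thm_resolvent}, we have $\|L_\e^{-1}\|_{L^\infty(\Omega)\to L^\infty(\Omega)}\le C\e^{-\mu}$, where $\mu=N+3n+2$.
\end{cor}

\begin{proof}
The Dirichlet Green operator $G=(-\Delta)^{-1}$ maps $L^r(\Omega)$ to $L^{\tilde r}(\Omega)$ when $r\ge2$ and $1/r-1/\tilde r=1/(2n)$. If $L_\e\phi=F$, then $\phi=G(F+V_\e\phi)$, and $\|V_\e\|_{L^\infty}\le C\e^{-2}$. Using this identity $n$ times gives $\|\phi\|_{L^\infty}\le C\e^{-2n}(\|\phi\|_{L^2}+\|F\|_{L^\infty})$.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}
\label{sec_main}

\subsection{Layer expansions and approximate solutions}

Set $\e=1/p$ and $u=p^{1/(p-1)}v$. Then \eqref{eq_LE} becomes
\begin{equation}\label{eq_v}
\Delta v+g_\e(v)=0\ \text{ in }\Omega,\qquad v|_{\p\Omega}=0,\qquad g_\e(v)=\e^{-1}|v|^{\frac1\e-1}v .
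\end{equation}
Near $\Gamma$ we write $v=\kappa(1+\e U(t/\e,y))$. As long as $1+\e U>0$, \eqref{eq_coord} gives $\rho(\Delta v+g_\e(v))=\kappa\e^{-1}\cE(U)$, where
\begin{equation}\label{eq_inner}
\cE(U)=U_{ss}+\e^2\cD(\e s)U+\rho(\e s,y)f_\e(U),\qquad f_\e(U)=(1+\e U)^{1/\e}.
\end{equation}
We write $\rho=\rho_0(y)+t\rho_1(y)+\cO(t^2)$.

Let $\cP$ be the algebra of smooth functions $w$ on $\R\times\Gamma$ for which there are polynomials $w^\pm$ in $s$, with coefficients in $C^\infty(\Gamma)$, such that all derivatives of $w-w^\pm$ are $\cO(\jap s^{-\infty})$ as $s\to\pm\infty$. It is stable under differentiation, under $\int_0^s$, and under translations $s\mapsto s+\alpha(y)$. The space $\cS$ is the ideal of those $w$ with $w^\pm=0$.

We look for a formal series $U=\sum_{k\ge0}\e^kU_k$, $U_k\in\cP$, with
\begin{equation}\label{eq_U0}
U_0=\log(q_0/\rho_0),
\end{equation}
where $q_0$ is as in \eqref{eq_q0} for some $s_0$. Then $\p_sU_0=-Z$ and $\p_s^2U_0+\rho_0e^{U_0}=0$. Moreover, $U_0^\pm$ is affine in $s$ with slope $\mp1$.

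The Taylor series of $f_\e(U)$ in $\e$ is $e^U$ times a series with coefficients polynomial in $U$ and leading term $1$. Expanding $\rho$ and $\cD$ at $t=0$ as well, we may regard $\cE(U)$ as a formal series with coefficients in $\cP$. As $e^{U_0}\in\cS$, we have
\begin{equation}\label{eq_polypart}
\cE(U)^\pm=U^\pm_{ss}+\e^2\cD(\e s)U^\pm .
\end{equation}

The equation $w_{ss}+q_0w=0$ has the solutions $Z$ and $\tilde Z=(s-s_0)Z-2$. They belong to $\cP$, their Wronskian is $1$, and $\tilde Z^\pm$ has slope $\pm1$. By variation of constants, $\p_s^2+q_0$ maps $\cP$ onto $\cP$.

We call $h$ \emph{piecewise harmonic} if it is harmonic in $\Omega\setminus\Gamma$, smooth up to $\p\Omega$ and up to $\Gamma$ from either side, and zero on $\p\Omega$. Its restrictions to $\pm t\ge0$ in the collar are denoted by $h^\pm$.

\begin{prop}\label{prop_formal}
There are piecewise harmonic functions $h_0,h_1,\dots$ and a formal series $U$ as above such that $\cE(U)=0$ and
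\begin{equation}\label{eq_match}
U^\pm=\mp s+\kappa\sum_{k\ge0}\e^kh_k^\pm(\e s,y),
\end{equation}
where the right hand side is expanded in powers of $\e$.
\end{prop}

\begin{proof}
We show by induction on $k\ge0$ that there are $U$ and $h_0,\dots,h_{k-1}$ such that, at $s=t=0$ in (b) and (c),
\begin{itemize}
\item[(a)] $\cE(U)\equiv0\mod\e^{k+1}$,
\item[(b)] $U^\pm\equiv\kappa\sum_{j<k}\e^jh_j^\pm\mod\e^k$,
\item[(c)] $\p_sU^\pm\equiv\mp1+\kappa\sum_{j<k}\e^{j+1}\p_th_j^\pm\mod\e^{k+1}$.
\end{itemize}
For $k=0$ take $U=U_0$ with $s_0=0$. Assume that (a)--(c) hold for some $k$.

Adding $\e^{k+1}w$ to $U$ changes $\cE(U)$ by $\e^{k+1}(w_{ss}+q_0w)$ modulo $\e^{k+2}$. With a suitable $w\in\cP$, we thus arrange that $\cE(U)\equiv0\mod\e^{k+2}$. This does not affect (b) or (c).

Let $b^\pm$ be the coefficient of $\e^k$ in $U^\pm|_{s=0}$, and let $a^\pm$ be the coefficient of $\e^{k+1}$ in $\p_sU^\pm|_{s=0}$. By Lemma \ref{lem_trans} there is a piecewise harmonic $h_k$ such that, on $\Gamma$,
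\[
\kappa(h_k^++h_k^-)=b^++b^-,\qquad\kappa(\p_th_k^++\p_th_k^-)=a^++a^- .
\]
Hence $\kappa h_k^\pm=b^\pm\mp\alpha$ and $\kappa\p_th_k^\pm=a^\pm\pm\beta$ on $\Gamma$, for some $\alpha,\beta\in C^\infty(\Gamma)$. After adding $\e^{k+1}\beta\tilde Z$ to $U$, we have (a) and (c) with $k+1$ in place of $k$.

To obtain (b) we translate the layer. Put
\[
U^*(s,y)=U(s+\e^k\alpha(y),y)+\e^{k+1}\alpha\rho_1/\rho_0 .
\]
For $k=0$ this changes $s_0$, and for $k\ge1$ the right hand side is expanded in $\e$. For $c\in C^\infty(\Gamma)$ we have, modulo $\e^{k+2}$,
\[
f_\e(U+\e^{k+1}c)\equiv(1+\e^{k+1}c)f_\e(U),\qquad
\rho(\e s,y)\Big(1+\e^{k+1}\frac{\alpha\rho_1}{\rho_0}\Big)\equiv\rho(\e s+\e^{k+1}\alpha,y).
\]
The translation also commutes with $\e^2\cD(\e s)$ modulo $\e^{k+2}$. Therefore
\[
\cE(U^*)\equiv\cE(U)(s+\e^k\alpha,y)\equiv0\mod\e^{k+2}.
\]
By \eqref{eq_polypart} we have $U^\pm_{ss}\equiv0\mod\e^2$, so the translation does not change $\p_sU^\pm|_{s=0}$ modulo $\e^{k+2}$. Since $U_0^\pm$ has slope $\mp1$, it changes $U^\pm|_{s=0}$ by $\mp\e^k\alpha$ modulo $\e^{k+1}$. Thus $U^*$ satisfies (a)--(c) with $k+1$ in place of $k$.

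For $k\ge1$ this step leaves $U_0,\dots,U_{k-1}$ unchanged. In the limit we obtain a formal solution of $\cE(U)=0$ for which the two sides of \eqref{eq_match} have the same Cauchy data at $s=0$. Both sides solve $W_{ss}+\e^2\cD(\e s)W=0$, by \eqref{eq_polypart} and \eqref{eq_coord}. This equation determines the coefficients of $W$ recursively from the Cauchy data, so \eqref{eq_match} holds.
\end{proof}

It follows from \eqref{eq_match} that $U_k^\pm$ has degree at most $k$ for $k\ge1$. Define $q_k\in\cS$ by the formal identity
\[
\rho(\e s,y)f_\e'(U)=\sum_{k\ge0}\e^kq_k .
\]
By \eqref{eq_U0}, this agrees with \eqref{eq_q0} for $k=0$.

\begin{lem}\label{lem_orth}
The function $q_1$ satisfies \eqref{eq_orth}.
\end{lem}

\begin{proof}
Differentiate $\cE(U)=0$ in $s$ and take the coefficient of $\e$. As $\p_sU_0=-Z$, we find
\[
q_1Z=(\p_s^2+q_0)\p_sU_1+\frac{\rho_1}{\rho_0}q_0 .
\]
Multiply by $Z$ and integrate over $\R$. The first term gives $[Z\p_s^2U_1-Z_s\p_sU_1]_{-\infty}^{\infty}$, which is zero because $U_1^\pm$ are affine. The second gives zero because $q_0Z$ is odd in $s-s_0$.
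\end{proof}

\begin{prop}\label{prop_approx}
For every $\ell\ge1$ there is $K\ge1$ with the following property. Let $V_\e$ be defined by \eqref{eq_V} with the above $q_0,\dots,q_K$. For small $\e$ there is $v_\e\in C^\infty(\overline\Omega)$, vanishing on $\p\Omega$, such that $\|v_\e-\Theta(H)\|_{L^\infty}\le C\e$ and
\[
\|\Delta v_\e+g_\e(v_\e)\|_{L^\infty}+\|g_\e'(v_\e)-V_\e\|_{L^\infty}\le C\e^\ell .
\]
\end{prop}

\begin{proof}
Let $U^K=\sum_{k\le K}\e^kU_k$ and
\[
v^{\rm in}=\kappa\big(1+\e U^K(t/\e,y)\big),\qquad v^{\rm out}=\Theta(H)+\sum_{k\le K}\e^{k+1}h_k .
\]
Choose $\chi\in C_0^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$, and set
\[
v_\e=\chi(\e^{1/4}s)v^{\rm in}+\big(1-\chi(\e^{1/4}s)\big)v^{\rm out}.
\]
For $|s|\le2\e^{-1/4}$ we have $U^K=-|s|+\cO(1)$. With \eqref{eq_signs}, this gives $v_\e=\Theta(H)+\cO(\e)$ on $\Omega$. We estimate the errors in two regions.

\emph{The region $|s|\le\e^{-1/4}$.} Here $v_\e=v^{\rm in}$ and $g_\e'(v_\e)=\e^{-2}f_\e'(U^K)$. Fix $(s,y)$ and regard $U^K$ as a function of the parameter on the interval $[0,\e]$. On this interval $U^K\le C$, $U^K=\cO(\jap s)$, and $\p_\e^jU^K=\cO(\jap s^j)$ for $j\ge1$. The same $\cO$-bounds hold for the derivatives in $s$ and $y$.

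We have $\log f_\e(U)=U\vartheta(\e U)$, where $\vartheta(x)=x^{-1}\log(1+x)$ is smooth near $0$. Hence $\p_\e^j\log f_\e(U^K)=\cO(\jap s^{j+1})$, while $f_\e(U^K)\le C$. It follows that for $j\ge1$ the $j$-th derivatives in $\e$ of $\cE(U^K)$ and of $\rho(\e s,y)f_\e'(U^K)$ are $\cO(\jap s^{2j})$. Their Taylor coefficients up to order $K$ are those of the formal series. By Taylor's formula,
\[
|\cE(U^K)|+\Big|\rho f_\e'(U^K)-\sum_{k\le K}\e^kq_k\Big|\le C(\e\jap s^2)^{K+1}\le C\e^{(K+1)/2}.
\]
Both errors in the proposition are therefore $\cO(\e^{(K-3)/2})$ in this region.

\emph{The rest of $\Omega$.} Here $|\Theta(H)|\le1-\e^{3/4}$, so $|v_\e|\le1-\e^{3/4}/2$. Thus $g_\e(v_\e)$ and $g_\e'(v_\e)$ are $\cO(\e^\infty)$. So is $V_\e$, because $q_k\in\cS$. The function $v^{\rm out}$ is harmonic. For $\e^{-1/4}\le|s|\le2\e^{-1/4}$, \eqref{eq_match} and Taylor's formula show that $\e^{-1}(v^{\rm in}-v^{\rm out})$ is $\cO((\e\jap s)^{K+1})$, together with its derivatives in $(s,y)$ of order at most two. Hence $\Delta v_\e=\cO(\e^{(K-1)/2})$.

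It remains to take $K\ge2\ell+3$.
\end{proof}

\subsection{Main part of the proof of Theorem \ref{thm_main}}

Let $\mu=N+3n+2$, and apply Proposition \ref{prop_approx} with $\ell=2\mu+5$. By Lemma \ref{lem_orth}, the results of Section \ref{sec_resolvent} apply to $L_\e=-\Delta-V_\e$. Let $J$ be the set given by Theorem \ref{thm_resolvent}, and let $p=\e^{-1}\notin J$ be large.

The function $v=v_\e+\phi$ solves \eqref{eq_v} if $\phi$ is a fixed point of
\[
\mathcal F(\phi)=L_\e^{-1}\Big[\Delta v_\e+g_\e(v_\e)+\big(g_\e'(v_\e)-V_\e\big)\phi+\big(g_\e(v_\e+\phi)-g_\e(v_\e)-g_\e'(v_\e)\phi\big)\Big].
\]
We work in the closed ball $\|\phi\|_{L^\infty}\le\e^{\mu+4}$. For $|v|\le1+C\e$ we have $|g_\e''(v)|\le C'\e^{-3}$. By Corollary \ref{cor_resolvent},
\[
\|\mathcal F(0)\|_{L^\infty}\le C\e^{\ell-\mu}=C\e^{\mu+5},
\]
and the Lipschitz constant of $\mathcal F$ on the ball is at most $C\e^{-\mu}(\e^\ell+\e^{\mu+1})\le C\e$. For small $\e$, the map $\mathcal F$ is thus a contraction of the ball into itself.

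Its fixed point gives a bounded weak solution $v$ of \eqref{eq_v}, and $v\in C^2(\overline\Omega)$ by elliptic regularity. We have $\|v-\Theta(H)\|_{L^\infty}\le C\e$, which is \eqref{eq_profile}. Since $|\Theta(H)|=1$ on $\Gamma$, the solution is nontrivial.

Finally, suppose that $0\le H\le2$. Then $\Theta(H)\ge0$, so $v_-=\max(-v,0)\le C\e$. Testing \eqref{eq_v} against $v_-$ gives
\[
\lambda_1\int v_-^2\,dx\le\int|\nabla v_-|^2\,dx=p\int v_-^{p+1}\,dx\le p\,(C/p)^{p-1}\int v_-^2\,dx .
\]
For large $p$ this forces $v_-=0$, and the strong maximum principle gives $v>0$ in $\Omega$. Theorem \ref{thm_main} is proved. \qed

\section{Proof of Theorem \ref{thm_cavity}}
\label{sec_cavity}

Let $h$ be the harmonic function which equals $0$ on one component of $\p\Omega$ and $1$ on all the others. By Hopf's lemma, $\nabla h\ne0$ on $\p\Omega$, so the critical set of $h$ is a compact subset of $\Omega$. The function $h$ is real analytic in $\Omega$. The \L ojasiewicz inequality \cite{Loj} states that each $x_0\in\Omega$ has a neighborhood in which $|h-h(x_0)|^\theta\le C|\nabla h|$, for some $0<\theta<1$. Hence $h$ is locally constant on its critical set, and it has only finitely many critical values.

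(i) For an integer $r\ge1$, put $H_r=2^rh$. This function satisfies (H) unless $2^rc$ is an odd integer for some critical value $c$ of $h$. For each $c$ this happens for at most one $r$. Thus $H_r$ satisfies (H) for all large $r$.

Choose $k$ such values of $r$. The $2k$ functions $\pm\Theta(H_r)$ are pairwise distinct, as one sees near $\{h=0\}$, where they equal $\pm2^rh$. We apply Theorem \ref{thm_main} to each $H_r$. By \eqref{eq_profile}, the resulting solutions and their negatives are pairwise distinct when $p$ is large. We take $J$ to be the union of the $k$ exceptional sets and a sufficiently long interval $[1,p_0]$.

(ii) Suppose that $\Omega$ admits a function $0\le H\le2$ satisfying (H). Solve the Dirichlet problem with the same boundary constants on a nearby domain. By Schauder estimates the solution, pulled back to $\Omega$, is $C^1$-close to $H$. Hence $1$ remains a regular value, which proves openness.

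For density, let $\Omega$ be arbitrary and put $\Omega_\eta=\{x\in\Omega:h(x)<1-\eta\}$. For small $\eta>0$ the function $h$ has no critical values in $[1-\eta,1]$. Its gradient flow shows that $\Omega_\eta$ is a smooth domain diffeomorphic to $\Omega$, and that $\Omega_\eta\to\Omega$ in $C^\infty$ as $\eta\to0$. For all small $\eta>0$, the number $(1-\eta)/2$ is a regular value of $h$. Thus $H=2h/(1-\eta)$ satisfies (H) and $0\le H\le2$ on $\Omega_\eta$.

For any domain with such a function $H$, Theorem \ref{thm_main} provides the positive solution. \qed

\section{Proof of Theorem \ref{thm_Gelfand}}
\label{sec_Gelfand}

Put $\e=1/p$ and $u=v/\e$. For $\lambda=p^2e^{-p}$, the problem \eqref{eq_Gelfand} takes the form \eqref{eq_v} with
\[
g_\e(v)=\e^{-1}e^{(v-1)/\e}.
\]
Since $0\le H\le2$, we have $\kappa=1$, and the layer equation is \eqref{eq_inner} with $f_\e(U)=e^U$.

Proposition \ref{prop_formal} and Lemma \ref{lem_orth} use only that $f_\e(U)$ is $e^U$ times a series with polynomial coefficients and leading term $1$. They therefore hold in this case. The proof of Proposition \ref{prop_approx} applies with $\vartheta=1$, because $g_\e(v)$ and $g_\e'(v)$ are $\cO(\e^\infty)$ for $v\le1-\e^{3/4}/2$. We also have $|g_\e''(v)|\le C'\e^{-3}$ for $v\le1+C\e$. The contraction argument of Section \ref{sec_main} now gives a solution with $\|v-\Theta(H)\|_{L^\infty}\le C\e$, which is the assertion. \qed

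\appendix

\section{A one-dimensional inequality}
\label{app_1d}

Let $q_0$, $Z$, $e$ be the functions \eqref{eq_q0} with $s_0=0$. Let $E$ be the Hilbert space of functions $Y\in W^{1,2}_{\rm loc}(\R)$ with finite norm
\[
\|Y\|_E^2=\int\big(Y'^2+\jap s^{-4}Y^2\big)\,ds .
\]

\begin{lem}\label{lem_1d}
There is $c>0$ such that, for all $Y\in E$,
\[
B(Y):=\int\big(Y'^2-q_0Y^2\big)\,ds+\Big(\int Ye\,ds\Big)^2\ge c\,\|Y-\alpha Z\|_E^2,
\]
where $\alpha Z$ is the orthogonal projection in $E$ of $Y$ onto $\R Z$.
\end{lem}

\begin{proof}
We use the classical factorization of the P\"oschl--Teller operator. With $b=\p_s+Z/2$, we have
\[
b^*b=-\p_s^2-q_0+\tfrac14,\qquad bb^*=-\p_s^2+\tfrac14,\qquad\ker b=\R e .
\]
Since $b^*b$ and $bb^*$ have the same nonzero spectrum, $-\p_s^2-q_0\ge0$ on the orthogonal complement of $e$ in $L^2(\R)$. It follows that
\begin{equation}\label{eq_Bpos}
B(Y)\ge\frac34\Big(\int Ye\,ds\Big)^2
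\end{equation}
for $Y\in C_0^\infty(\R)$. Every $Y\in E$ satisfies $Y(s)=o(|s|^{1/2})$ at infinity, so cutting off shows that $C_0^\infty(\R)$ is dense in $E$. Thus \eqref{eq_Bpos} holds on $E$.

The bound $|Y(s)|\le C\jap s^{1/2}\|Y\|_E$ and the Arzel\`a--Ascoli theorem show that $E$ embeds compactly into $L^2(\jap s^{-4}ds)$. Hence $B$ is the quadratic form of a nonnegative operator on $E$ which differs from the identity by a compact operator. Such a form is coercive on the orthogonal complement of its kernel.

If $Y$ lies in the kernel, then $\int Ye\,ds=0$ by \eqref{eq_Bpos}, and therefore $Y''+q_0Y=0$. The solution $sZ-2$ of this equation is not in $E$, so $Y\in\R Z$. Conversely, $B(Z)=0$. The kernel is therefore $\R Z$, and the lemma follows.
\end{proof}

\section{A transmission problem}
\label{app_trans}

\begin{lem}\label{lem_trans}
For all $a,b\in C^\infty(\Gamma)$ there is a piecewise harmonic function $h$ such that $h^++h^-=b$ and $\p_th^++\p_th^-=a$ on $\Gamma$.
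\end{lem}

\begin{proof}
By \eqref{eq_signs}, the function $\psi=\omega h$ has to be piecewise harmonic with the jumps
\[
\psi^+-\psi^-=-\kappa b,\qquad\p_t\psi^+-\p_t\psi^-=-\kappa a\quad\text{on }\Gamma .
\]
By \eqref{eq_coord} and Borel's lemma, there is a smooth function $\psi_0$ on $\{0\le t<4t_0\}$, vanishing for $t\ge t_0$, which has the Cauchy data $(-\kappa b,-\kappa a)$ at $t=0$ and for which $\Delta\psi_0$ vanishes to infinite order at $t=0$. Extend $\psi_0$ by zero to the rest of $\Omega$. Its Laplacian, computed on $\Omega\setminus\Gamma$, extends to a function $F\in C^\infty(\overline\Omega)$. Let $\psi_1\in C^\infty(\overline\Omega)$ solve $-\Delta\psi_1=F$ with $\psi_1|_{\p\Omega}=0$. Then $h=\omega(\psi_0+\psi_1)$ has the required properties.
\end{proof}

\end{document}
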